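# The D(2) property for finite reflection groups

Claude

*Autonomous unpublished manuscript*

## Abstract

Is a finite 3-complex which is cohomologically 2-dimensional always homotopy equivalent to a finite 2-complex? For finite fundamental groups this question, the D(2) problem, is open. We answer it positively for every finite Coxeter group whose diagram is connected or has an even label. This covers every irreducible finite real reflection group, and the product of $D_8$ with an arbitrary finite Coxeter group.

We construct an efficient presentation of each such group, and show that its algebraic 2-complexes are determined by their Euler characteristics.

## Introduction

A finite group $G$ has the *D(2) property* if every finite 3-complex with fundamental group $G$, whose third cohomology vanishes for all coefficient bundles, is homotopy equivalent to a finite 2-complex. By Johnson's realization theorem [10], this holds if and only if every algebraic 2-complex over $G$ is realized, up to chain homotopy, by a presentation.

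Johnson proved the property for the dihedral groups $D_{4n+2}$, Mannan for $D_8$ [12, Theorem 2.3.4], and Mannan and O'Shea for the remaining dihedral groups [13]. It is also known for finite abelian groups, finite subgroups of $SO(3)$ [6, 7], and various groups with periodic cohomology (see [8, 14]). Counterexamples with infinite fundamental group were announced in 2026 [15, 1].

The dihedral groups are the finite Coxeter groups of rank two. We remove the restriction on the rank.

**Theorem A.** *Let $W$ be a finite Coxeter group whose diagram is connected, or has an edge with an even label. Then $W$ has an efficient presentation and satisfies the D(2) property. Finite 2-complexes with fundamental group $W$ are determined up to homotopy by their Euler characteristics.*

Chapter One gives a criterion for the uniqueness of algebraic 2-complexes. It belongs to the circle of ideas of Browning [2] and Hambleton–Kreck [7], and uses Fox ideals as in Lustig [11].

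Chapter Two constructs the presentations and verifies the criterion. Even for symmetric groups, the best general bound we know of in print is three generators and seven relations [5]. Our device for combining relations is in the spirit of [17] and [5]. For type $\mathsf E$ we rely on two balanced presentations found by computer in [3].

We use the following notation. Modules are right modules, permutations act on the right, and $x^g=g^{-1}xg$. The fixed points and coinvariants of a module are $M^G$ and $M_G$.

An *algebraic 2-complex* is an exact sequence $C_2\to C_1\to C_0\to\mathbb Z\to0$ with the $C_i$ finitely generated and free over $\mathbb Z[G]$. For finite $G$ its Euler characteristic $\chi$ is at least
$$\chi(G):=1+(\text{minimal number of generators of }H_2(G;\mathbb Z)).$$
A presentation with $d$ generators and $k$ relations has $\chi=1-d+k$. It is *efficient* if $\chi=\chi(G)$.

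# Chapter 1. Algebraic methods

## §1.1 Full modules

**Definition 1.1.1.** The *Fox ideal* $I$ of an algebraic 2-complex is the two-sided ideal generated by the coordinates of the elements of $J=\ker(C_2\to C_1)$. A module $M$ is *full* if $MI=0$.

For a presentation with relation module $R=C_2/J$, fullness says that every assignment of elements of $M$ to the relators extends to a map $R\to M$. Pushing out along that map gives an extension of $G$ by $M$, with lifts of the generators at which the relators take the assigned values.

If $M$ is finite, counting cochains gives
$$|\mathrm{Hom}_G(R,M)|=|M|^{d-1}\,\frac{|H^0(G;M)|\,|H^2(G;M)|}{|H^1(G;M)|}.\tag{1}$$
So the fraction is at most $|M|^\chi$, with equality exactly when $M$ is full. Over a field write $h^i=\dim H^i$ and $e(G,M)=h^0-h^1+h^2$. Then $e(G,M)\le\chi\dim M$, with equality exactly when $M$ is full.

**Lemma 1.1.2.**

(i) *If a power $w^n$ is a relator, then $w$ acts trivially on every full module.*

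(ii) *A full module is full for every subpresentation.*

(iii) *If $G$ is a finite subgroup of $S^3$, then $e(G,M)=\dim M_G$.*

Proof: (i) The class of $w^n$ in $R$ is fixed by $w$. (ii) Restrict the maps $R\to M$. (iii) The manifold $S^3/G$ has the cohomology of $G$ in degrees at most 2. It has Euler characteristic zero, and its third cohomology is $M_G$. □

## §1.2 Uniqueness of algebraic 2-complexes

**Theorem 1.2.1.** *Let $Y$ be an algebraic 2-complex over a finite group $G$, with $\chi(Y)\ge2$ and $|\mathbb Z[G]/I|\le2$. Then every algebraic 2-complex $Y'$ with $\chi(Y')=\chi(Y)$ is chain homotopy equivalent to $Y$.*

Proof: Apply Schanuel's lemma in degrees 0 and 1, as in [12, Theorem 1.1.1]. After elementary expansions, which change neither $J$ nor $I$, the complexes have the same map $C_1\to C_0$. They are then given by surjections $C\to R$ and $C'\to R$ onto its kernel, with $C\cong C'\cong F=\mathbb Z[G]^k$. We want an isomorphism $C'\to C$ over $R$.

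Schanuel's lemma gives an isomorphism $\theta:C'\oplus F\to C\oplus F$ over $R$, where $F$ maps to zero in $R$. Write $\theta|_F=(j,\lambda)$, with $j:F\to J$ and $\lambda\in\Lambda=M_k(\mathbb Z[G])$. Put
$$T=\{\phi j' \mid j':F\to J,\ \phi:C\to F\}.$$
This set is closed under multiplication by $\Lambda$ on both sides, and it spans $\mathcal I=M_k(I)$. As $\theta|_F$ is split injective, $\lambda$ is invertible modulo $\mathcal I$. Since $GL_k(\mathbb Z)\to GL_k(\mathbb F_2)$ is onto, we may assume that $\lambda\equiv1$ modulo $\mathcal I$.

Call the automorphisms $(c,x)\mapsto(c+j'x,x)$ and $(c,x)\mapsto(c,x+\phi c)$ of $C\oplus F$ *elementary*. They lie over $R$. We claim that after localizing at any prime $p$, a product $\eta_p$ of elementary automorphisms takes $(j,\lambda)$ to $(0,1)$.

The localized ring $\Lambda$ is semilocal, so it has stable range one. Hence some $\lambda+\phi j$ is a unit, and we can move to $(0,\lambda)$ with $\lambda$ a unit in $1+\mathcal I$. If $t=\phi j'\in T$ and $1+t$ is a unit, we have moves
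$$(0,\lambda)\to(j'\lambda,\lambda)\to(j'\lambda,(1+t)\lambda)\to(0,(1+t)\lambda).$$
It therefore suffices to show that such units $1+t$ generate the units in $1+\mathcal I$.

Let $\mathfrak r$ be the radical of $\Lambda$. Modulo $\mathfrak r$, the ideal $\mathcal I$ is a product of matrix rings over finite fields, and $T$ contains every rank one matrix in each of them. Transvections and dilatations generate a general linear group, so we are reduced to units $1+x$ with $x\in\mathcal I\cap\mathfrak r$.

Let $f\in\mathcal I$ lift the identity element of $(\mathcal I+\mathfrak r)/\mathfrak r$, and write $x=fx+(1-f)x$. Expand $f$ in the first term, and $x$ in the second, as sums of elements of $T$. This expresses $x$ as a sum of elements of $T\cap\mathfrak r$. Adding these to 1 one at a time proves the claim.

So $\eta_p\theta$ is the identity on $F$, and induces an isomorphism $\alpha_p:C'_{(p)}\to C_{(p)}$ over $R$. Let $H$ be the algebraic group of automorphisms of $C\otimes\mathbb Q$ over $R$ having reduced norm 1 on $J\otimes\mathbb Q$. Elementary automorphisms are unipotent, so $\alpha_p\alpha_2^{-1}\in H(\mathbb Q)$.

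As $\chi(Y)\ge2$, every nontrivial simple $\mathbb Q[G]$-module occurs at least twice in $J\otimes\mathbb Q$. Thus $H$ is a semidirect product of a vector group with groups $SL_n(D)$, where $D$ is a division algebra and $n\ge2$. By strong approximation [16, Chapter 7], $H(\mathbb Q)$ is dense in the finite adelic points of $H$.

The elements of $H(\mathbb Q_p)$ taking $\alpha_2(C')\otimes\mathbb Z_p$ to $C\otimes\mathbb Z_p$ form a nonempty open set. For almost all $p$ it is the stabilizer of $C\otimes\mathbb Z_p$. Choose $\beta\in H(\mathbb Q)$ lying in all these sets. Then $\beta\alpha_2$ maps $C'$ onto $C$, over $R$. □

## §1.3 Combining relations

The next observation lets one relation do the work of two.

**Lemma 1.3.1.** *Suppose $y$ and $B$ commute with $h$, and $g^y=Bg'$. Then $(h^g)^y=h^{g'}$.*

Proof: $(h^g)^y=h^{yg^y}=h^{yBg'}=h^{g'}$. □

For example, if $g'=g$ and $g\in\langle h,h^g\rangle$, then $y$ commutes with $g$, and so $B=1$ as well.

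# Chapter 2. The D(2) problem for Coxeter groups

## §2.1 Finite Coxeter groups

Let $W$ be a finite Coxeter group and $W^+$ its subgroup of even elements. Let $a(W)$ be the number of conjugacy classes of reflections. Let $b(W)$ be the number of classes of commuting pairs of distinct Coxeter generators, where $\{s,t\}$ is identified with $\{s,t'\}$ if $tt'$ has odd order.

Howlett [9] showed that $H_2(W;\mathbb Z)$ is an elementary abelian 2-group of rank $a(W)+b(W)-r$, where $r$ is the number of components of the diagram. Hence
$$\chi(W\times W')=\chi(W)+\chi(W')-1+a(W)a(W').\tag{2}$$
For irreducible $W$ the values are as follows.

| $\chi(W)$ | Type |
|---|---|
| 1 | $\mathsf A_1$, $\mathsf I_2(2m+1)$ |
| 2 | $\mathsf A_n\ (n\ge3)$, $\mathsf I_2(2m)$, $\mathsf E_6$, $\mathsf E_7$, $\mathsf E_8$, $\mathsf H_3$, $\mathsf H_4$ |
| 3 | $\mathsf B_3$, $\mathsf D_n\ (n\ge5)$, $\mathsf F_4$ |
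| 4 | $\mathsf B_n\ (n\ge4)$, $\mathsf D_4$ |

We have $a(W)=2$ for $\mathsf B_n$, $\mathsf F_4$ and $\mathsf I_2(2m)$, and $a(W)=1$ for the other irreducible types. In rank at most two we use the efficient presentations
$$\langle s\mid s^2\rangle,\qquad\langle s,t\mid s^2,\ (st)^ms=t(st)^m\rangle,\qquad\langle s,t\mid s^2,t^2,(st)^{2m}\rangle.$$

We regard $W(\mathsf B_n)$ and $W(\mathsf D_n)$ as groups of signed permutations of $\{0,\dots,n-1\}$, with sign changes $\epsilon_i$.

The group $W(\mathsf E_n)$ is generated by $\mathrm{Sym}\{1,\dots,n\}$ and a reflection $r_{123}$, joined in the diagram to $(3\,4)$. The conjugates of $r_{123}$ under the symmetric group are written $r_T$, for triples $T$. We have $r_{abi}r_{abj}r_{abi}=(i\,j)$, and $r_Tr_{T'}$ has order 3 when $T$ and $T'$ are disjoint.

**Lemma 2.1.1.** *The simple group $W(\mathsf E_6)^+\cong U_4(2)$ is generated by $h=(1\,2\,3\,4\,5)$ and the involution $g=(5\,6)r_{123}$. Some reflection commutes with $h$.*

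Proof: The maximal subgroups of order divisible by 5 are $2^4{:}\mathrm{Alt}(5)$ and $\mathrm{Sym}(6)$ [4]. Each preserves a line in the reflection representation.

A line preserved by $h$ is orthogonal to the roots of $\mathrm{Sym}\{1,\dots,5\}$. If $g$ preserves it too, then it is orthogonal to the other two simple roots or lies in their span. The first is impossible. So is the second, as we see by pairing with the roots of $(3\,4)$ and $(4\,5)$.

For the last statement, take the highest root. □

**Lemma 2.1.2.** *Every irreducible $W$ is generated by two elements. If $a(W)=1$ and $W$ is not of type $\mathsf D_4$, they may be taken to be conjugate.*

Proof: In type $\mathsf D_n$, a subgroup which maps onto $\mathrm{Sym}(n)$ and contains a non-scalar diagonal element is the whole group. So $(1\,2\,3)$ and $(0\,1)\epsilon_0\epsilon_2$ generate $W(\mathsf D_4)$.

In the other cases we generate $W$ by an odd element $h$ and an involution $g$. Then $\langle h,h^g\rangle$ has index at most 2 and is not $W^+$, so it is $W$ when $a(W)=1$.

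*Paths.* Suppose the diagram is a path $s_0,\dots,s_m$, with all labels 3 except perhaps the last. Put $c=s_m\cdots s_0$. Then $s_i^c=s_{i+1}$ for $i\le m-2$, so
$$W=\langle s_0,c\rangle.\tag{3}$$
Take $g=s_0$, and for $h$ whichever of $c$ and $cs_0$ is odd.

*Type $\mathsf D_n$, $n\ge5$.* Take $g=(0\,1)\epsilon_2\epsilon_3$, and for $h$ whichever of $(0\ \cdots\ n-1)$ and $(1\ \cdots\ n-1)$ is odd. Then $(gg^h)^3$ is diagonal, with different signs at 3 and 4.

*Type $\mathsf E$.* For $\mathsf E_6$, multiply the element $h$ of Lemma 2.1.1 by a reflection commuting with it. For $\mathsf E_7$ take $h=-(1\ \cdots\ 7)$, and for $\mathsf E_8$ take $h=(1\ \cdots\ 8)$, with $g=r_{123}$. In these two cases the subgroup contains the long cycle and $gg^hg=(1\,4)$, so it is $W$.

Type $\mathsf F_4$ is covered by Proposition 2.3.3 below. □

## §2.2 Types A and B

In the free group on $s,c$ put $s_i=s^{c^i}$. Define an endomorphism $\varphi$ by $\varphi(s)=s_2$ and $\varphi(c)=cs_0s_1$.

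Let $W_n$ denote either $\mathrm{Sym}\{0,\dots,n-1\}$ or $W(\mathsf B_n)$, with $\tau=1$ or $\tau=\epsilon_{n-1}$ respectively. Map the free group to $W_n$ by $s\mapsto(0\,1)$ and $c\mapsto\tau\,(0\ 1\ \cdots\ n-1)$. Then $s_i\mapsto(i\ \,i+1)$ for $0\le i\le n-2$, and $y_n=cs_0\cdots s_{n-2}\mapsto\tau$.

The *basic relators* are $s^2$ and $(s_0s_1)^3$, together with $(s_0s_2)^2$ if $n\ge4$.

**Proposition 2.2.1.** *For $n\ge3$, the group $W_n$ is defined by the basic relators, one further relator $\rho_n$, and, in type $\mathsf B$, the square of a word representing $\tau$.*

Proof: The first two basic relators make $cs_0s_1$ commute with $s_0$. With the third, $cs_0s_1s_2$ commutes with both $s_0$ and $s_1$. So for $n=3,4$ we recover the Coxeter presentation by adding $\rho_n=y_n$ in type $\mathsf A$, or $\rho_n=(y_ns_{n-2})^4$ and $y_n^2$ in type $\mathsf B$.

We pass from $n$ to $n+2$. Let $x=s_1s_0$ if $n=3$, and $x=s_2s_1s_0$ otherwise. Take for $\rho_{n+2}$ the relation
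$$x^{c^2}=\varphi(x\rho_n),$$
and in type $\mathsf B$ apply $\varphi$ to the square. These relations hold in $W_{n+2}$, because $\varphi(s),\varphi(c)$ map to the standard generators of $W_n$ on $\{2,\dots,n+1\}$. Let $Q$ be the group they define along with all three basic relators.

In $Q$ the image of $\varphi$ commutes with $s_0$. Hence so does $x^{c^2}$, which is $s_3s_2$ or $s_4s_3s_2$. By (3), $s_0$ commutes with $s_3$, and also with $s_4$ if $n\ge4$. Therefore
$$\varphi(s_1)=s_3^{s_0s_1}=s_3,\qquad\text{and for }n\ge4,\quad\varphi(s_2)=s_4^{s_0s_1}=s_4.$$
So $\varphi(x)=x^{c^2}$, whence $\varphi(\rho_n)=1$. Also $\varphi$ takes the basic relators of $W_n$ to 1. Thus $\varphi$ induces a homomorphism $W_n\to Q$.

Now $Q$ is generated by $s_0,s_1$ and $\varphi(W_n)$, and $s_0$ commutes with $\varphi(W_n)$. The element $s_1$ commutes with $\varphi(s_1)=s_3$ and $\varphi(cs_0)=cs_0s_1s_2$. By (3), it commutes with the images of all Coxeter generators of $W_n$ other than the first. So $Q$ satisfies the Coxeter relations of $W_{n+2}$. □

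In type $\mathsf B$ this is an efficient presentation on two generators. In type $\mathsf A$ we must save one more relation. For $\varepsilon=\pm1$ let
$$\Gamma_\varepsilon=\langle s,c\mid(s_0s_1^\varepsilon)^3=s_0^2,\ \ (s_0^{-1}s_2^5)^2=s_1^{2\varepsilon}\rangle.$$

**Lemma 2.2.2.** *In $\Gamma_\varepsilon$ the element $z=s^2$ is central, $z^2=1$, and $s_2^{s_0}=s_2z$.*

Proof: Put $z_i=s_i^2$ and $w=s_0s_1^\varepsilon$. By the first relation $z_i$ commutes with $s_{i+1}$. By the second, $z_1$ then commutes with $s_0$.

Cubing $w^{s_0}=w^{-1}z_0z_1^\varepsilon$ gives $z_0=z_1^{-3\varepsilon}$. Hence $z_1^\varepsilon=s_2^{-6}$ and $z_0=s_2^{18}$, and the second relation becomes $(s_2^5)^{s_0}=s_2^7$. As $s_0$ commutes with $s_2^6$, we get $s_2^{30}=s_2^{42}$. Thus $z_1^2=1$ and $z_0=z_1$, and the claims follow. □

**Proposition 2.2.3.** *For $n\ge4$ and $\varepsilon=(-1)^n$, adding $\rho_n$ to $\Gamma_\varepsilon$ gives an efficient presentation of $\mathrm{Sym}(n)$.*

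Proof: The group obtained is a central extension of $\mathrm{Sym}(n)$ by $\langle z\rangle$. The element $\delta=cs_0s_1$ maps to a product of $n-3$ transpositions disjoint from $(0\,1)$. Each is conjugate to $(2\,3)$ in the centralizer of $(0\,1)$, so $s_0^\delta=s_0z^{n-3}$.

On the other hand $s_0^\delta=s_1^{s_0s_1}=s_0^{-1}(s_0s_1)^3$, which is $s_0z^n$ by the first relation. So $z=1$. □

## §2.3 Types D and F

**Proposition 2.3.1.** *For $n\ge5$, an efficient presentation of $W(\mathsf D_n)$ is obtained from that of $\mathrm{Sym}(n)$ by adding one generator and two relations.*

Proof: Let $U=\mathrm{Alt}\{2,\dots,n-1\}$ and $m=n-2$. For $n\ge6$ we first choose $h\in U$ of odd order fixing the point 2, and an odd permutation $g$ of $\{2,\dots,n-1\}$, such that $U=\langle h,ghg^{-1}\rangle$. To do so, relabel the points $1,\dots,m$, with the old point 2 becoming $m$.

If $m$ is even, take $h=(1\ \cdots\ m-1)$ and $g=(m-1\ \,m)$. These generate $\mathrm{Sym}(m)$, so $\langle h,h^g\rangle=U$.

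If $m$ is odd, take $h=(1\ \cdots\ m-2)$ and $g=g_0\,(m-1\ \,m)$, where $g_0=(1\ \,m-1)(2\ \,m)$. Then $ghg^{-1}=h^{g_0}$. The group $\langle h,h^{g_0}\rangle$ is transitive of odd degree and contains an $(m-2)$-cycle, so it is primitive. It contains the 5-cycle $h^{-1}h^{g_0}$, so for $m\ge9$ it is $U$ by Jordan's theorem. The same holds for $m=5,7$, where its order is divisible by 15 and 35 respectively.

Return to the original labels. For $n=5$ take $h=(2\,3\,4)$ and $g=(3\,4)$. In all cases add a generator $t$ and the relations
$$[t,s_0h]=1,\qquad t^g=s_1^{ts_1}.$$
They hold in $W(\mathsf D_n)$ for $t=s_0\epsilon_0\epsilon_1$.

By the first relation, $t$ commutes with $s_0$ and $h$. By the second, $t^2=1$, and for $n\ge6$ the element $t^g$ commutes with $h$. So $t$ commutes with $U$.

Let $t_i$ be the conjugate of $t$ by any even permutation of $\{1,\dots,n-1\}$ taking 1 to $i$. The second relation says $s_1=t_1t_2t_1$. Conjugating by $(1\,2)(3\,4)$ gives $s_1=t_2t_1t_2$. Hence $t^{s_1}=t_2=t^{gs_1}$, so $t$ commutes with $g$. All the Coxeter relations follow. □

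**Proposition 2.3.2.** *The group $W(\mathsf D_4)$ has an efficient presentation obtained by adding three relators to a presentation of a group $\tilde Q$ generated by three conjugates of an element $h$. Two of these relators commute with $h$ in $\tilde Q$, and one of them is $h^4$.*

Proof: The group $\langle h,k\mid hkh=khk,\ h^4,\ (hk)^3\rangle$ is the $(2,3,4)$ triangle group $\mathrm{Sym}(4)$. It has Coxeter generators $s_2=hkh$, $s_1=s_2^h$, $s_0=s_1^h$. Put
$$\tilde Q=\langle h,k,t\mid hkh=khk,\ \ ts_1t=s_1ts_1,\ \ [t,s_2]=1\rangle.$$
Adding $h^4$, $(hk)^3$ and $[t,s_0]$ gives $W(\mathsf D_4)$ with $\chi=4$. The first two of these commute with $h$ in $\tilde Q$.

A braid relation $xyx=yxy$ implies $y\in\langle x,x^y\rangle$. So $\langle h,h^k,h^t\rangle$ contains $k$, then $s_2^{h^t}=s_1^t$, and then $t$. □

**Proposition 2.3.3.** *The group $W(\mathsf F_4)$ has an efficient presentation on two generators.*

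Proof: In the free group on $u,y$ put
$$s_1=u^3,\qquad s_2=s_1^{ys_1},\qquad s_4=ys_2^{-1},\qquad s_3=u^2s_4.$$
Impose
$$s_1s_2s_1=s_2s_1s_2,\qquad(u^2)^{s_4}=u^4,\qquad s_2^{s_4}=s_4^2s_2,\qquad(s_2s_3)^4=1.$$
These hold in $W(\mathsf F_4)$ with $u=s_1s_4s_3$ and $y=s_4s_2$.

The first relation gives $s_1^{s_2}=s_1^y$, so $s_4$ commutes with $s_1$. Cubing the second then gives $u^6=1$. By Lemma 1.3.1 with $h=s_1$, the third gives $[s_2,s_4]=s_4^2=1$. So the $s_i$ satisfy the Coxeter relations, and they generate the group. □

## §2.4 Types E and H

By [3], the universal central extension of every simple group of order less than $10^5$ has a balanced presentation. We use this for $S=\mathrm{Alt}(5)$, $\mathrm{Alt}(8)$ and $U_4(2)$. For each of these the extension $L$ has centre $\langle z\rangle$ of order two.

For each $W$ we choose $U\le S\le W^+$ and $t\in W$ normalizing $U$. We write $\alpha$ for the automorphism of $U$ induced by $t$. We also choose $k\in U$ commuting with $t$, together with $h\in\langle k\rangle$ and $g\in U$, such that $U=\langle k,h^g\rangle$. Lastly we choose a relator $B$ of $W$. Unless $g=1$, it is a word in $t$ and elements of $S$ commuting with $h$.

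- **$\mathsf H_3$.** Take $S=U=W^+$, $t=-1$ and $B=t^2$. Let $k=h$ have order 5, and let $g$ be an involution generating $S$ with $h$.

- **$\mathsf E_6$.** Take $S=U=W^+$, with $k=h$ and $g$ as in Lemma 2.1.1. Let $t$ be a reflection commuting with $h$, and $B=t^2$.

- **$\mathsf H_4$ and $\mathsf E_7$.** Let $t,s,s'$ be the first three nodes from one end of the diagram. In $\mathsf H_4$ start at the end away from the label 5. In $\mathsf E_7$ they are $(6\,7),(5\,6),(4\,5)$. Let $W_0$ be generated by the nodes other than $t$, and $P$ by those other than $t,s$. Take
$$S=W_0^+,\qquad U=P^+,\qquad w=ss',\qquad B=t^{-2}(tw)^4.$$
For $\mathsf H_4$ let $k=h$ generate $U\cong\mathbb Z/5$, and let $g=1$. For $\mathsf E_7$ take $h=(1\,2\,3)$, $k=h\,(4\,5)r_{123}$ and $g=(1\,4)(2\,5)$. Here $U=2^4{:}\mathrm{Alt}(5)$, the elements $h,h^g$ generate $\mathrm{Alt}(5)$, and $k^3$ is a nontrivial element of $2^4$.

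- **$\mathsf E_8$.** Take $S=\mathrm{Alt}(8)$ and $t=r_{123}$, and let $U$ be the stabilizer of $\{1,2,3\}$. Put $h=(1\,2)(4\,5)$, $k=h\,(6\,7\,8)$ and $g=(1\,2\,3)(4\,5\,6)$. Then $\langle k,h^g\rangle$ projects onto $\mathrm{Sym}(3)$ and $\mathrm{Sym}(5)$, so it is $U$. With $v=(3\,6\,7)$ and $\kappa=(1\,4)(2\,5)$, let $B$ be the relator of
$$t\,t^v\,t=(3\,6)(6\,7)\,(t^{v\kappa})^{-1}\,t^{v^2\kappa}\,t^{v\kappa}.$$

**Lemma 2.4.1.** *In each case the group $Q=\langle S,t\mid u^t=\alpha(u)\ (u\in U),\ B\rangle$ is $W$.*

Proof: This is clear for $\mathsf H_3$ and $\mathsf E_6$. In all cases $Q$ maps onto $W$.

*Types $\mathsf H_4$ and $\mathsf E_7$.* The element $\zeta=t^2=(tw)^4$ commutes with $t$, $w$ and $U$, so it is central. First work modulo $\zeta$.

Then $\langle t,w\rangle$ is a quotient of the $(2,3,4)$ triangle group, so it maps isomorphically to $\langle t,s,s'\rangle\le W$. This defines elements $s,s'$ of $Q/\langle\zeta\rangle$, and $s$ inverts $w$.

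Let $r$ be any remaining node. The involution $sr\in S$ satisfies $(sr)w\in U$, so it interchanges $t$ and $t^{w^{-1}}=t^s$. It therefore commutes with $s=tt^st=t^stt^s$. These involutions and $w$ generate $S$, so $\langle S,s\rangle\cong W_0$. As $t$ commutes with $\langle U,s'\rangle=P$, the Coxeter relations hold. Thus $Q/\langle\zeta\rangle=W$.

Since $S$ is perfect, $B$ shows that $\zeta$ lies in the commutator subgroup of $Q$. So $\langle\zeta\rangle$ is a quotient of $H_2(W;\mathbb Z)=\mathbb Z/2$. Let $r$ be the other neighbour of $s'$. In $W$, the element $(tw)^2$ is conjugate to $ts'$, hence to $tr$, and hence to $sr$. The last of these has a lift of order two, lying in $S$. Therefore $\zeta=(tw)^4=1$.

*Type $\mathsf E_8$.* As $t$ commutes with $U$, we have conjugates $t_T$ indexed by triples and permuted by $S$. Conjugating $B$ gives, for any seven distinct points,
$$t_{abi}\,t_{abj}\,t_{abi}=(i\,j)(j\,l)\;t_{cdj}^{-1}\,t_{cdl}\,t_{cdj}.\tag{4}$$
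The left side is unchanged when $b$ is replaced by the eighth point. Varying $c,d,l$, we see that it depends only on $i,j$. In the same way $\sigma_{jl}=t_{cdj}^{-1}t_{cdl}t_{cdj}$ depends only on $j,l$.

The left side equals $t_{abi}^2\sigma_{ij}$. So $t_T^2=t_{T'}^2$ whenever $T$ meets $T'$. All the $t_T^2$ are therefore equal to one central element $\zeta$, and (4) reads
$$\zeta\sigma_{ij}=(i\,j)(j\,l)\,\sigma_{jl}.$$
Following this round a triangle and a quadrilateral of indices gives $\zeta^3=\zeta^4=1$. Hence $t^2=1$, and $\sigma_{ij}=(i\,j)(1\,2)\sigma_{12}$ for all $i\ne j$.

Since $S$ permutes the $\sigma_{ij}$ through their indices, the involution $\sigma_{12}$ acts on $S$ as $(1\,2)$ does. So $\langle S,\sigma_{12}\rangle=\mathrm{Sym}(8)$, with $\sigma_{ij}=(i\,j)$. In particular
$$(3\,4)=t_{123}t_{124}t_{123}=t_{124}t_{123}t_{124}.$$
Thus $t\,(3\,4)$ has order 3, and $t^{(3\,4)}=t_{124}=t^{(3\,4)(5\,6)}$. So $t$ commutes with $(5\,6)$ as well as with $U$, and the Coxeter relations hold. □

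If $k$ has order 5, let $\tilde k\in L$ be its lift of order 10. If $k$ has order 6, let $\tilde k$ be any lift. In that case $k^3$ is a product of two orthogonal reflections and $L$ is the spin cover of $S$, so $\tilde k^6=z$. Lift $g$, $\alpha(g)$ and $B$ arbitrarily.

**Proposition 2.4.2.** *Adding to a balanced presentation of $L$ the generator $t$ and the relations*
$$\tilde k^{\,t}=\tilde kz,\qquad g^t=B\,\alpha(g)\tag{5}$$
*gives an efficient presentation of $W$.*

Proof: Take powers of the first relation. If $k$ has order 5 we get $z=1$, and if $k$ has order 6 we find that $z$ is central.

Modulo $z$, the element $t$ acts as $\alpha$ on $k$, and on $h^g$ by Lemma 1.3.1. So it acts as $\alpha$ on $U$, and then $B=1$. By Lemma 2.4.1 we have a central extension of $W$ by $\langle z\rangle$.

It remains to kill $z$ for $\mathsf E_7$ and $\mathsf E_8$. Taking commutators of lifts with $t$ defines a homomorphism $C_W(t)\to\langle z\rangle$, and it sends $k$ to $z$. It kills $k^2$, which has order 3. It also kills $k^3$, which is a product of two conjugate reflections in the subgroup of type $\mathsf D_6$ or $\mathsf E_7$ orthogonal to $t$. So $z=1$. The presentation has $\chi=2$. □

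## §2.5 Direct products

**Proposition 2.5.1.** *If the diagram of $W$ has an edge with an even label, then $W$ has an efficient presentation.*

Proof: We add components one at a time. For the partial product $P$, with $a=a(P)$, we maintain the following condition.

> $(*)$ An efficient presentation of $P$ is obtained by adding $k\ge\max(3,2a-2)$ relators to a presentation of a group $\Pi$ which is generated by $a$ elements $x_1,\dots,x_a$.

The presentation of $\Pi$ may have more than $a$ generators. Start with a component having an even label. It has an efficient presentation with two generators and at least three relators, so $(*)$ holds with $\Pi$ free. In particular $a\ge2$ throughout.

Let $Q$ be the next component. Suppose first that $a(Q)=2$, or that $Q$ has type $\mathsf A_1$. Then $Q$ has an efficient presentation on $a(Q)$ generators. Adjoin these freely to $\Pi$. Add the relators of $Q$ and the commutators of its generators with the $x_i$. By (2), this preserves $(*)$.

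Otherwise, an efficient presentation of $Q$ is obtained by adding a set $\mathcal R$ of relators to a presentation of a group $\tilde Q=\langle h,h^{g_1},\dots,h^{g_\ell}\rangle$. For type $\mathsf D_4$ we use Proposition 2.3.2, with $\ell=2$ and $|\mathcal R|=3$. For the other types we use Lemma 2.1.2, with $\ell=1$ and $\mathcal R$ empty.

Let $\Pi'$ be $\Pi*\tilde Q$ modulo $[x_j,h]$ for $j\le\ell$. Since $h^{x_jg_j}=h^{g_j}$, it is generated by the $a+1$ elements
$$h,\qquad x_jg_j\ \ (j\le\ell),\qquad x_i\ \ (i>\ell).$$
Add the relators $[x_i,h]$ for $i>\ell$. Now $h$ commutes with all $k$ old relators and, if $\ell=2$, with two members of $\mathcal R$. By $(*)$ we can choose $\ell a$ of these, and label them $B_{ij}$ for $i\le a$ and $j\le\ell$. Impose
$$g_j^{x_i}=B_{ij}\,g_j,$$
together with the remaining old relators and members of $\mathcal R$.

By Lemma 1.3.1, each $x_i$ commutes with every $h^{g_j}$, and so with $\tilde Q$. Therefore every $B_{ij}=1$, and we have presented $P\times Q$. The Euler characteristic is $\chi(P)+\chi(Q)-1+a$, as required by (2). The number of relators added to $\Pi'$ is $k+|\mathcal R|+a-\ell\ge2a$, so $(*)$ is preserved. □

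## §2.6 The Fox ideal

By (1), whether a finite module is full does not depend on which efficient presentation is used.

**Proposition 2.6.1.** *If $W$ is irreducible, then $W$ acts trivially on every simple full module $M$.*

Proof: Let $p$ be the characteristic of $M$. In rank at most two, and in types $\mathsf B$ and $\mathsf D_4$, Lemma 1.1.2(i) applies to elements which normally generate $W$. Type $\mathsf D_n$ with $n\ge5$ follows from type $\mathsf A$ by Lemma 1.1.2(ii).

In the remaining cases it suffices to show that $W^+$ acts trivially. Indeed, for the sign module with $p$ odd,
$$e(W,M)\le h^2(W^+,\mathbb F_p)\le1<\chi(W).$$
The middle inequality follows from the Schur multipliers [4] in types $\mathsf A$, $\mathsf E$ and $\mathsf H$. For $\mathsf F_4$, the group $W^+$ has a normal 2-subgroup with quotient $(\mathbb Z/3)^2\rtimes\{\pm1\}$, which gives the same bound.

Note that in types $\mathsf E$ and $\mathsf H$ the subgroup $S$ normally generates $W^+$.

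*Type $\mathsf F_4$.* By Lemma 1.1.2(i), $s_2s_3$ acts trivially, and it normally generates $W^+$.

*Type $\mathsf H$.* Here $L$ is the binary icosahedral group. It acts trivially by Lemma 1.1.2(ii) and (iii).

*Type $\mathsf A$.* By Lemma 2.2.2, $\Gamma_\varepsilon$ is an HNN extension of the binary octahedral group $V=\langle s_0,s_1,s_2\rangle$ along the subgroup $D=\langle s_0,s_1\rangle\cong\mathbb Z/3\rtimes\mathbb Z/4$. Lemma 1.1.2 and the Mayer–Vietoris sequence give
$$\dim M=e(\Gamma_\varepsilon,M)\le\dim M_V+h^1(D,M)-h^0(D,M).$$
If $p=2$, then $H^*(D;M)=H^*(\mathbb Z/4;M^{\mathbb Z/3})$, so $h^1(D,M)\le h^0(D,M)$. Thus $V$ acts trivially.

If $p$ is odd, let $M^\pm$ be the eigenspaces of $s_0$. A derivation on $D$ vanishes at $z$, so its value at $s_i$ is negated by $s_i$. Hence
$$h^1(D,M)-h^0(D,M)\le2\dim M^--\dim M.$$
As $\dim M_V\le\dim M^+$, we get $M=M^-$. So $W^+$ acts trivially.

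In type $\mathsf E$, suppose for a contradiction that $W^+$ acts nontrivially, so that $M^{W^+}=0$. We work in the extensions of $W$ by $M$ described in §1.1. Take all the relations to hold except the last, which becomes
$$g^t=mB\alpha(g),\qquad m\in M\text{ arbitrary}.\tag{6}$$
Then $z\in M^W=0$, so $S$ lifts to the extension, $t$ commutes with $k$, and $B\in M^h$. If $m\in M^h$, then Lemma 1.3.1 shows that $t$ acts on $U$ as $\alpha$, and that $m=B^{-1}$.

*Types $\mathsf E_6$ and $\mathsf E_7$.* We first show that $M^h=0$. Take $m\in M^h$. For $\mathsf E_6$, the element $B=t^2$ commutes with $S$ and $t$, so $m=0$.

For $\mathsf E_7$, the element $B$ commutes with $(1\,2)r_{123}\in U$, which therefore acts trivially on $M^h$. The reflections $r_{123},(4\,5),(5\,6),(6\,7)$ are conjugate in the centralizer of $\mathrm{Sym}\{1,2,3\}$. So $\mathrm{Alt}\{4,\dots,7\}$ acts trivially on $M^h$. Comparing dimensions, disjoint 3-cycles have the same fixed space, and hence so do all 3-cycles. Thus $M^h$ is fixed by $\mathrm{Alt}(7)$ and $(1\,2)r_{123}$, which generate $W^+$. So $M^h=0$.

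Now $B=1$ in (6), and $g$ is an involution. Squaring (6) shows that $\alpha(g)$ acts on $M$ as $-1$. As $S$ is simple, it acts trivially, a contradiction.

*Type $\mathsf E_8$.* First keep only the relations of $L$, and let $\tilde k^{\,t}=\tilde kzm$ with $m$ arbitrary. Here $z\in M^S$ and $2z=0$. Taking sixth powers gives $mN=z(t-1)$, where $N=1+k+\dots+k^5$. We claim that $MN=0$. This is clear if $p$ is odd.

If $p=2$, then $MN$ is fixed pointwise by $U$ and $t$. It is preserved by $r_{678}$ and $r_{345}$, since they commute with $k$. The products $r_{123}r_{678}$ and $r_{678}r_{345}$ have order 3, so both these reflections fix $MN$ pointwise. Hence so do $r_{456}$, which is conjugate to $r_{678}$ under $U$, and $(3\,6)=r_{345}r_{456}r_{345}$. Thus $MN\subset M^W=0$.

Put $w=(6\,7\,8)$ and $M'=M(1+w+w^2)$. We have shown that $h$ acts as $-1$ on $M'$. So do its conjugates in $\mathrm{Alt}\{1,\dots,5\}$.

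If $p$ is odd, considering a Klein four-group of such conjugates gives $M'=0$. Then the Klein four-group in $\mathrm{Alt}\{5,\dots,8\}$ acts trivially on $M$, because $w$ permutes its three nontrivial eigenspaces cyclically. This is a contradiction.

If $p=2$, then $M'=M^w$ is fixed by $\mathrm{Alt}\{1,\dots,5\}$. As before, all 3-cycles have the same fixed space. This space is preserved by $\mathrm{Sym}(8)$ and $t$, so it is zero.

Return to (6). If $t$ and $u\in U$ both commute with a 3-cycle, then $u^tu^{-1}\in M$ is fixed by that 3-cycle, and so is trivial. Starting from $w$, we find that $t$ commutes with $(1\,2\,3)$, then with $\mathrm{Alt}\{4,\dots,8\}$, and so with $g$. Hence $m=B^{-1}\in M^h$ for every $m$. So $h$ acts trivially, a contradiction. □

**Proposition 2.6.2.** *Let $W$ be any finite Coxeter group with $\chi(W)\ge2$. The Fox ideal of an efficient presentation of $W$ has index at most 2.*

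Proof: As $\chi\ge2$, the module $J\otimes\mathbb Q$ has a nonzero free summand, so $\mathbb Z[W]/I$ is finite.

We first show that every simple full module is trivial. Extend scalars to $\overline{\mathbb F}_p$. A simple constituent $M$ is a tensor product of simple modules $M_i$ for the components $W_i$. By Lemma 2.1.2, $h^1(W_i,M_i)\le\dim M_i$ when $M_i$ is nontrivial. We apply the Künneth formula.

If three or more $M_i$ are nontrivial, then $e(W,M)=0$. If exactly two are, then $e(W,M)\le\dim M$. If only $M_1$ is, write $W=W_1\times W'$. Then Proposition 2.6.1 and (2) give
$$e(W,M)\le e(W_1,M_1)+a(W')\,h^1(W_1,M_1)<\chi(W)\dim M.$$
So a simple full module is a trivial $\mathbb F_p$, and (1) forces $p=2$.

Now let $M=\mathbb Z[W]/I$, which is a full module. It is a finite 2-group with trivial composition factors, so elements of odd order act trivially on it.

Take the Coxeter generators, with relation module $R$. Consider the following relators:

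- $s^2$, for one generator $s$ in each conjugacy class;
- the braid relator of each edge;
- one commutator from each of the $b(W)$ classes.

We claim that a map $R\to M$ vanishing on these is zero. In the corresponding extension all the generators are involutions. Suppose $s$ commutes there with $t$, that $s$ commutes with $t'$ in $W$, and that $tt'$ has odd order. Then $(tt')^s=tt'm$ with $m\in M$. Since $tt'$ centralizes the 2-group $M$, comparing orders shows that $m$ is trivial. So all the Coxeter relations hold, which proves the claim.

By Howlett's formula, a presentation with this many relators would have $\chi=\chi(W)$. As $M$ is full, (1) shows that these relators take arbitrary values in $M$. The value of $s^2$ is fixed by $s$, so $W$ acts trivially and $M=\mathbb Z/2^j$.

If $j\ge1$, the fraction in (1) is $2^{j+\chi-1}$. It must equal $2^{j\chi}$, so $j=1$. □

**Proof of Theorem A.** Efficient presentations were constructed in §§2.1–2.5. If $\chi(W)=1$, then $W$ is cyclic or dihedral, and the other assertions are known [6, 7, 10].

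Otherwise let $X$ be the Cayley complex of an efficient presentation. Any algebraic 2-complex $Y'$ over $W$ has Euler characteristic $\chi(W)+q$ for some $q\ge0$. The Fox ideal of $X\vee\bigvee_qS^2$ has index at most 2. For $q=0$ this is Proposition 2.6.2, and for $q>0$ the ideal is the whole group ring.

By Theorem 1.2.1, $Y'$ is realized by $X\vee\bigvee_qS^2$. So $W$ has the D(2) property. The classification follows, since a 2-complex is determined up to homotopy by its algebraic 2-complex [10]. □

## §2.7 Summary of results concerning the D(2) problem for Coxeter groups

The D(2) property holds for every finite Coxeter group whose diagram is connected or has an even label, and there is exactly one homotopy type of finite 2-complex for each Euler characteristic $\chi\ge\chi(W)$.

Theorem A does not cover disconnected diagrams with all labels odd. For those groups, Theorem 1.2.1 and Proposition 2.6.2 show that the same conclusions follow from the existence of one efficient presentation, which we have not constructed in general. The D(2) problem for arbitrary finite groups remains open.
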